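\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
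\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\sH}{\mathsf H}
\newcommand{\sv}{\mathsf v}
\newcommand{\bpi}{\boldsymbol\pi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{A Colmez functor for $\GL_n(K)$\\ and local--global compatibility at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K/\Q_p$ be a finite extension and let $n\geq2$. We construct an analogue of Colmez's functor for $\GL_n(K)$ and evaluate it on Hecke eigenspaces in the mod $p$ and completed cohomology of compact unitary Shimura varieties. Under standard global hypotheses, the result is nonzero and finite-dimensional, and a multiple of it is a multiple of the local Galois representation. In particular, for the varieties of Harris and Taylor, every eigenspace determines the local Galois representation. Nothing is assumed about $p$, $K$ or this local representation. For $n=2$ and varieties of Hilbert type, we obtain the tensor induction predicted by Breuil--Herzig--Hu--Morra--Schraen, up to multiplicity, both modulo $p$ and in characteristic zero.
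\end{abstract}

\section{Introduction}\label{sec:intro}

Fix a prime $p$, a finite extension $K$ of $\Q_p$ and an integer $n\geq2$, and put $G=\GL_n(K)$. Hecke eigenspaces in the mod $p$ and completed cohomology of unitary Shimura varieties are admissible representations of $G$. They are expected to realize a $p$-adic local Langlands correspondence. The most basic part of this expectation is that an eigenspace determines the local Galois representation attached to its Hecke eigenvalues. For $\GL_2(\Q_p)$ and modular curves this follows from the work of Emerton \cite{Eme11}, and the Galois representation is recovered by Colmez's functor \cite{Col10}.

Breuil \cite{Bre15} extended Colmez's functor to split groups, and Breuil--Herzig--Hu--Morra--Schraen \cite{BHH25a} conjectured that it sends mod $p$ eigenspaces to sums of copies of a tensor induction. They proved this when $n=2$, $K$ is unramified, and the local representation is semisimple and generic; see \cite{Wan24} for the non-semisimple case. For larger $n$, an eigenspace is known to determine the local representation in generic Fontaine--Laffaille cases \cite{LLMPQ}, and in non-critical crystabelline cases over $\Q_p$ \cite{Din25}. Scholze's functor \cite{Sch18} gives the same conclusion for multiplicity-free mod $p$ representations, assuming that completed homology is flat over the Hecke algebra \cite{Liu21,LQ21}. These results for larger $n$ concern definite unitary groups.

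The finiteness results of \cite{BHH25a} rest on a graded annihilation condition. For $n=2$ and any $K$, Sorgdrager \cite{Sor26} derived such a condition from the Casimir operators. Zhao \cite{Zhao26} showed that it makes an infinite-dimensional module finite and faithful over the Iwasawa algebra of a ramified torus, which has been applied to finite length in \cite{DLLM26}. These theorems measure the size of an eigenspace. Here we use a Casimir condition to extract a Galois representation from it, for all $n$ and $K$, and we identify this representation.

Fix a field $E$ with $\Q_p\subseteq E\subseteq K$. In Section~\ref{subsec:functors} we define a functor $\VV$ from smooth mod $p^k$ representations of $G$, and from unitary Banach representations, to representations of the Weil group $W_E$. Its definition is local and uses only the action of a Borel subgroup.

Consider a compact unitary Shimura variety whose group has $G$ as a factor at $p$, with signature $(1,n-1)$ at the $E$-linear embeddings of $K$ and $(0,n)$ at all other embeddings. For $E=K$ these include the varieties of \cite{HT01}. Let $\sH$ be its middle cohomology with coefficients in $\Q_p/\Z_p$ and infinite level in $G$, localized at a maximal ideal $\fm$, and let $\TT$ be the completed Hecke algebra. We make three global hypotheses, stated in Section~\ref{subsec:shimura}: the other degrees vanish after localization (H1), the infinitesimal character is given by Sen weights (H2), and
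\[
 \sH\cong\rho\otimes_\TT\bpi\tag{H3}
\]
for a representation $\rho$ of $\Gal_E$ and a representation $\bpi$ of $G$. For the varieties of \cite{HT01}, $\rho$ has dimension $n$, and the hypotheses follow from known results if the \emph{global} residual representation is absolutely irreducible, not induced, and generic at an auxiliary prime.

Let $\fp$ be either $\fm$ or the kernel of a $\Z_p$-algebra map $\TT\to\overline\Q_p$. Write $\rho_\fp$ for the specialization of $\rho$. Write $\pi_\fp$ for the smooth representation $\bpi[\fm]$ in the first case, and for the Banach representation $(\varprojlim_k\bpi[\fp,p^k])[1/p]$ in the second.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
Assume {\rm(H1)--(H3)}. Then $\VV(\pi_\fp)$ has finite dimension $d\geq1$ over the residue field of $\fp$, and
\[
 \VV(\pi_\fp)^{\oplus\dim\rho}\cong\rho_\fp^{\oplus d}.
\]
\end{theorem}

\begin{corollary}[Corollary~\ref{cor:determination}]
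Under the same hypotheses, the $\GL_n(K)$-representation $\pi_\fp$ is nonzero and determines $\rho_\fp$ up to isomorphism.
\end{corollary}

For $E=K$ this recovers the whole $n$-dimensional representation of $\Gal_K$. This includes its extension classes and, when it is de Rham, its Hodge filtration. The prime $\fp$ need not be classical, and no patching is used.

\begin{corollary}[Corollary~\ref{cor:tensor}]
Assume {\rm(H1)--(H3)}, with $n=2$ and $E=\Q_p$. Then Breuil's functor sends $\pi_\fm$ to a nonzero finite-dimensional representation. Up to a twist, a multiple of it is a multiple of the tensor induction of the local Galois representation from $K$ to $\Q_p$.
\end{corollary}

This is the conjecture of \cite{BHH25a} for $\GL_2(K)$, up to multiplicity, in a different global setting. We do not treat definite unitary groups. For $n\geq3$ our functor uses different characters on different simple root groups, and we claim nothing about Breuil's functor.

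The proof has a local and a geometric part. The local part concerns a space $V(\pi)$ of Frobenius-invariant Whittaker vectors, for a Whittaker character with values in a perfectoid field of characteristic $p$. We attach to $\pi$ a set of Higgs fields on the Fargues--Fontaine curve, and the Casimir operators force them to be nilpotent. Near a Whittaker character the nilpotent Higgs fields have a simple form, and the microlocalization of $\pi^\vee$ is finite over the unipotent group. We deduce that $V$ is finite and exact, and that it takes $\bpi$ to a faithful $\TT$-module.

The geometric part is a symmetry. The cohomology of the Shimura variety depends on a point $x$ of the curve, namely the untilt over which the variety is taken. The Whittaker character depends on a second point $y$. We show that the Whittaker coefficient of the cohomology is unchanged when $x$ and $y$ are exchanged. This exchanges the Galois action on cohomology with the Galois action defined by $\VV$.

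Several of the ideas used are due to others. The passage from Casimir operators to characteristic $p$ follows \cite{Sor26}, and microlocalization along the unipotent group appears in \cite{BHH25a,Zhao26}. Lemma~\ref{lem:slice} is an analogue of the criterion of Hausel--Hitchin \cite{HH22} for very stable Higgs bundles. Proposition~\ref{prop:imprimitivity} combines Rodier's way of separating Whittaker vectors \cite{Rod75} with limits of $p^j$th powers, as in \cite{Ard12}. The symmetry is a form of the relation between Hecke operators and Whittaker coefficients in Drinfeld's construction \cite{Dri83}; divisors on the curve are used for $\GL_2$ in \cite{BHH25b,BHH26}.

Section~\ref{sec:background} sets up the filtrations, the functors and the Shimura varieties. Section~\ref{sec:casimir} establishes the Casimir condition, and Section~\ref{sec:local} proves finiteness and faithfulness. Section~\ref{sec:exchange} proves the symmetry. Section~\ref{sec:main} deduces the results above.

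\section{Background}\label{sec:background}

\subsection{Groups and characters}\label{subsec:groups}

Let $N\subset G$ be the upper unitriangular group, with Lie algebra $\mathfrak n$, and let $\overline B$ be the lower triangular group. Put $\fg=M_n(K)$, $\fg_0=M_n(\cO_K)$, $d_0=\dim_{\Q_p}\fg$, and
\[
 N_0=N(\cO_K),\qquad s=\diag(p^{n-1},\ldots,p,1).
\]
For $m\geq2$ the uniform group $H_m=1+p^m\fg_0$ is the product of $\overline B_m=\overline B\cap H_m$ and $N_m=N\cap H_m$. Choose a $\Z_p$-basis $X_1,\ldots,X_{d_0}$ of $\fg_0$ consisting of matrices with one nonzero entry. The lower triangular ones, indexed by $I^-$, precede those in $\mathfrak n$, indexed by $I^+$. Let $\ell:K\to\Q_p$ be the trace, scaled by a power of $p$ so that $\ell(\cO_K)=\Z_p$. Modules are right modules; the Pontryagin dual $\pi^\vee$ of a representation has the transposed action.

For an affinoid perfectoid space $S=\Spa(R,R^+)$ over $\overline\F_p$, let $\cX_S$ be the Fargues--Fontaine curve for $\Q_p$, and put $\cX_{K,S}=\cX_S\otimes_{\Q_p}K$. We use the following facts \cite{FF18}, \cite[\S~II.2]{FS21}. The map $\alpha\mapsto\log[\alpha]$ is an isomorphism of $\Q_p$-vector spaces
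\[
 1+R^{\circ\circ}\cong H^0(\cX_S,\cO(1)),
\]
and the value of $\log[\alpha]$ at an untilt is $\log\alpha^\sharp$. If $R=C$ is an algebraically closed field, then $H^0(\cX_{K,C},\cO)=K$. A nonzero section of $\cO(1)$ on $\cX_C$ has a single zero, which is simple and determines the section up to $\Q_p^\times$.

Put $C_0=\Cp^\flat$. Let $\varepsilon=1+z\in C_0$ be a generator of $\Z_p(1)$, put $L=\F_p((z))$, and normalize $v(z)=1$. Fix distinct positive integers $a_1,\ldots,a_{n-1}$ prime to $p$, with $a_{n-1}=1$, and put
\[
 \varepsilon_i=1+z^{a_i},\quad b_i=\log[\varepsilon_i],\quad
 \psi(u)=\prod_i\varepsilon_i^{\ell(u_{i,i+1})},\quad
 \chi_0(X)=\prod_i\varepsilon_i^{\ell(X_{i,i+1})}
\]
for $u\in N$ and $X\in\fg$. Since $v(\varepsilon_i^a-1)\in a_ip^\Z$ for $a\in\Q_p^\times$, the $b_i$ have pairwise distinct zeros.

A \emph{character} of $\fg$ is a continuous homomorphism $\chi:\fg\to1+\fm_C$, where $C$ is an algebraically closed perfectoid field of characteristic $p$. There is a unique matrix $\theta_\chi$ of sections of $\cO(1)$ on $\cX_{K,C}$ with
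\[
 \log[\chi(X)]=\ell(\tr(\theta_\chi X)).
\]
We call $\chi$ \emph{nilpotent} if $\theta_\chi$ is. Equivalently, $P(\log[\chi])=0$ for all the \emph{Casimir polynomials} $P\in\operatorname{Sym}^d_{\Q_p}(\fg)^G$, given by $P(\theta)=\ell(a\tr\theta^d)$ with $a\in K$ and $d\geq1$. For $u\in N$ put $(u\chi)(X)=\chi(u^{-1}Xu)$.

\begin{lemma}\label{lem:slice}
Suppose that $C$ is a valued extension of $L$. A nilpotent character which agrees with $\chi_0$ on $\mathfrak n$ equals $u\chi_0$ for a unique $u\in N$. For $\beta>0$, the set
\[
 N[\beta]=\{u\in N: v(u\chi_0(X)-1)\geq\beta\text{ for all }X\in\fg_0\}
\]
is compact.
\end{lemma}

\begin{proof}
Put $\theta=\theta_\chi$. The condition on $\mathfrak n$ says that $\theta e_i\in b_ie_{i+1}+\langle e_1,\ldots,e_i\rangle$ for $i<n$. At a zero of $b_i$, the matrix $\theta$ preserves $\langle e_1,\ldots,e_i\rangle$ and is nilpotent, so $\theta^ie_1$ vanishes there. The zeros of $b_1\cdots b_{n-1}$ on $\cX_{K,C}$ are simple. Hence the equations
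\begin{equation}\label{eq:slice}
 \theta^ie_1=b_1\cdots b_i\,ue_{i+1}\qquad(0\leq i<n)
\end{equation}
define a unitriangular matrix $u$ of regular functions, so $u\in N$. Since $\theta^n=0$, they say that $\theta=u\theta_{\chi_0}u^{-1}$.

The matrices $u\theta_{\chi_0}u^{-1}$ lie in the finite-dimensional space $\sum_ib_i\fg$. In this space the inequalities define a closed $\Z_p$-submodule containing no line, hence a compact set. By \eqref{eq:slice}, the closed set $N[\beta]$ is bounded.
\end{proof}

\subsection{Filtered Iwasawa algebras}\label{subsec:filtrations}

Let $A$ be a power series ring over $\Z_p$ and put $\Lambda=A[[H_m]]$. Put $g_i=\exp(p^mX_i)$ and $x_i=g_i-c_i$, where $c_i\in A$ has constant term $1$. Every element of $\Lambda$ is uniquely a series, with Teichm\"uller coefficients, in ordered monomials in $p$, the variables of $A$, and the $x_i$. Give these elements positive weights. Let $\Fil^a\Lambda$ be the closed span of their products, in any order, of weight at least $a$, and write $\deg$ for the resulting degree.

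Suppose that $\deg[x_i,x_l]$ always exceeds the sum of the weights of $x_i$ and $x_l$. Reordering products then shows that $\Fil^a\Lambda$ is the closed span of the ordered monomials of weight at least $a$. Thus $\gr\Lambda$ is a polynomial ring over $\F_p$. We use two such filtrations.
\begin{enumerate}
\item[(F1)] Here $A=\Z_p[[T]]$ with $T=(T_1,\ldots,T_g)$, $m=2$ and $c_i=1$. The $x_i$ have weight $1$, the $T_l$ have an integer weight $\tau\geq1$, and $p$ has a real weight at least $3$.
\item[(F2)] Here $A=\Z_p[[Z]]$, $0<\beta<1<\delta$ are rational, and $\beta p^m>2\delta$. For $i\in I^-$, take $c_i=1$ and give $x_i$ weight $\beta p^m$. For $i\in I^+$, take $c_i=\prod_l(1+Z^{a_l})^{\ell((g_i)_{l,l+1})}$ and give $x_i$ weight $\delta p^m$. The weights of $Z$ and $p$ are $1$ and $p^{2m}$. We may also adjoin variables $T$ of weight $\tau$.
\end{enumerate}
To check the condition, write $[x_i,x_l]=(h-1)g_lg_i$ with $h\in H_{2m}$. Then $h-1\in\mathfrak a_m^{p^m}+p\Lambda$, where $\mathfrak a_m$ is the augmentation ideal of $H_m$, and in (F2) we have $\mathfrak a_m\subseteq\Fil^{\beta p^m}\Lambda$. Under $Z\mapsto[z]$ we have $c_i\equiv[\psi(g_i)]$ modulo $p^m$ for $i\in I^+$.

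A finitely generated module carries the filtration $\Fil^aM=M\Fil^a\Lambda$. For rational weights we use the Artin--Rees property of these filtrations and the exactness of microlocalization; see \cite{LvO96} and \cite[\S~4]{AWZ08}.

\subsection{The functors}\label{subsec:functors}

For a smooth $N$-module $\mathcal Q$ put
\[
 \cH^0(N,\mathcal Q)=\varinjlim_{N'}\mathcal Q^{N'}.
\]
Here $N'$ runs through increasing compact open subgroups, and the transition maps are the traces. Suppose that an automorphism $\Phi$ of the group $\mathcal Q$ intertwines $u$ with $sus^{-1}$. Let $\cU$ be $\Phi$ followed by the trace from $sN'{s^{-1}}$ to $N'$, for $N'=s^{-a}N_0s^a$. It induces $\Phi$ on the limit. On $\cU$-fixed vectors the transition maps are powers of $\Phi^{-1}$, so they are bijective. Therefore
\begin{equation}\label{eq:fixed}
 \cH^0(N,\mathcal Q)^{\Phi=1}=(\mathcal Q^{N_0})^{\cU=1}.
\end{equation}

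Let $\pi$ be a smooth representation of $G$ over $\Z/p^k$. Let $R$ be a perfectoid Tate ring of characteristic $p$, and let $\eta:N\to1+R^{\circ\circ}$ be a continuous homomorphism. The discrete group $\BB(R)=W(R)/W(R^{\circ\circ})$ is torsion-free. On $\pi\otimes_{\Z_p}\BB(R)$ put
\begin{equation}\label{eq:star}
 u*w=[\eta(u)]^{-1}uw,\qquad\Phi=s\otimes\varphi.
\end{equation}
The action $*$ is smooth, and $\Phi$ is as above because $\eta(sus^{-1})=\eta(u)^p$. We define left exact functors
\[
 V_\eta(\pi,R)=\cH^0(N,\pi\otimes\BB(R))^{\Phi=1},\qquad
 V(\pi)=V_\psi(\pi,C_0).
\]

To obtain a Galois action we move one zero of $b_{n-1}$. Put
\[
 \cS=\Spa C_0\times_{\overline\F_p}\Spa C_0.
\]
The two projections give untilts $x$ and $y$ over $\Cp$, hence divisors on $\cX_{E,\cS}$. We regard $\cS$ as a space over $C_0$ through $y$. Let $t\in H^0(\cX_{E,C_0},\cO_E(1))$ be a Lubin--Tate period, that is, a section of the standard line bundle of degree one whose divisor is the untilt $\Cp$. Let $t_x,t_y$ be its two pullbacks. Then $b_{n-1}=t_yb'$, where $b'$ does not vanish at $y$. Define a character $\psi_x$ of $N$ over $\cS$ by
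\[
 \log[\psi_x(u)]=\ell\Bigl(\sum_{i<n-1}b_iu_{i,i+1}+t_xb'u_{n-1,n}\Bigr).
\]
The same formula with $t_y$ gives $\psi_y=\psi$.

The Weil group $W_E$ acts $\overline\F_p$-linearly on $C_0$, by the Galois action composed with a power of $\varphi$. We let it act on $\cS$ through the first factor. It preserves the divisor $x$, so $g(t_x)=\xi(g)t_x$ for a character $\xi:W_E\to E^\times$. Let $\cS^\circ\subset\cS$ be the open subset where no $b_i$ vanishes at $x$.

\begin{definition}
Put
\[
 \VV(\pi)=\varprojlim_{\Spa(R,R^+)\subset\cS^\circ}V_{\psi_x}(\pi,R),
\]
the limit being over affinoid open subsets. An element $g\in W_E$ acts by $\mathsf d(g)\otimes g$, where $\mathsf d(g)=\diag(1,\ldots,1,\xi(g)^{-1})$. For a unitary Banach representation $\Pi$ with unit ball $\Pi^\circ$, put $\VV(\Pi)=(\varprojlim_k\VV(\Pi^\circ/p^k))[1/p]$.
\end{definition}

\begin{lemma}\label{lem:connected}
The space $\cS^\circ$ is connected.
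\end{lemma}

\begin{proof}
Let $z_x$ be the pullback of $z$ from the first factor. Then $\cS$ is a torsor under the absolute Galois group of $\overline\F_p((z_x))$ over the perfected punctured open disc with coordinate $z_x$. The subset $\cS^\circ$ is the preimage of the complement of the classical points $1+z_x=\varepsilon_i^a$, $a\in\Q_p^\times$. This complement is an increasing union of annuli with finitely many discs removed, so it is connected. A nonempty open and closed subset of $\cS^\circ$ therefore surjects onto it. The fibre over a Gauss point with $v(z_x)\notin\Q$ is a single point, since finite extensions of $\overline\F_p((z_x))$ are totally ramified. Hence two such subsets cannot be disjoint.
\end{proof}

\subsection{Shimura varieties}\label{subsec:shimura}

Fix a unitary Shimura datum of PEL type with projective Shimura varieties, whose group over $\Q_p$ is
\[
 \operatorname{Res}_{K/\Q_p}\GL_n\times G'\times\mathbb G_m.
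\]
The last factor is the similitude. We assume that the Hodge cocharacter has signature $(1,n-1)$ at the embeddings $\sigma\in\Hom_E(K,\Cp)$, and is trivial at the other embeddings of $K$ and on $G'$. The varieties are then defined over $E$. Fix a neat level away from $p$, a level in $G'(\Q_p)$, and the level $\Z_p^\times$ in $\mathbb G_m$. Write $\Sh_H$ for the variety of level $H\subset G$, and $q$ for its dimension.

For an untilt $x$ of $S$ over $\Cp$, let $\Delta_x\subset\cX_{K,S}$ be the preimage of its divisor on $\cX_{E,S}$. It is a disjoint union of divisors $x_\sigma$, for $\sigma\in\Hom_E(K,\Cp)$. Let $Y_x$ be the pullback to $S$ of the diamond $\varprojlim_H\Sh_{H,\Cp}^\diamond$. It is spatial when $S$ is affinoid, and compact subgroups of $G$ act freely on it.

\begin{theorem}[{\cite{Zhang23}, \cite[Thm.~I]{DvHKZ}}]\label{thm:igusa}
There is a v-stack $\mathcal I$ over $\overline\F_p$, independent of $x$, whose points $a\in\mathcal I(S')$ carry rank $n$ vector bundles $\cE_a$ on $\cX_{K,S'}$, with the following property. For $S'$ over $S$, the set $Y_x(S')$ consists of the tuples $(a,\sv_1,\ldots,\sv_n)$, up to isomorphism, where
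\[
 \sv=(\sv_1,\ldots,\sv_n):\cO^n\to\cE_a
\]
and $\det\sv$ has divisor $\Delta_x$. The group $G$ acts by $\sv\mapsto\sv g$, and the Hecke operators away from $G$ act through $\mathcal I$.
\end{theorem}

This is the Cartesian square relating the Shimura variety, the flag variety, the Igusa stack and the stack of bundles. We have chosen the identification of the first factor with $\GL_n$ so that modifications go in the stated direction. The stack $\mathcal I$ is obtained from the Igusa stack by trivializing the $G'$-bundle and identifying the similitude line bundle with $\cO(\pm1)$, both up to the fixed levels. This uses the isomorphism $\cO(x)\cong\cO(1)$ on $\cX_S$ given by $\log[\varepsilon]$, which $W_E$ preserves up to $p^\Z\Z_p^\times$.

Since $Y_x$ depends only on $\Delta_x$, the action of $W_E$ on $C_0$ lifts to $Y_x$. The absolute Frobenius of the Igusa stack is canonically trivial \cite{DvHKZ}. Hence the induced action on \'etale cohomology is the usual Galois action, twisted by an unramified character with values in the powers of the Hecke operator $p\in\mathbb G_m(\Q_p)$. We always use this twisted action.

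Let $\fm$ be a maximal ideal, of residue characteristic $p$ and occurring in the cohomology, of the $\Z_p$-algebra generated by this operator and the spherical Hecke operators. Put
\[
 \sH=\varinjlim_HH^q(\Sh_{H,\Cp},\Q_p/\Z_p)_\fm.
\]
Let $\TT$ be the completed Hecke algebra acting faithfully on $\sH$, and write $\fm$ also for its maximal ideal. Our hypotheses are as follows.
\begin{enumerate}
\item[(H1)] $H^i(\Sh_{H,\Cp},\F_p)_\fm=0$ for all $H$ and all $i\ne q$.
\item[(H2)] The ring $\TT$ is noetherian, and there is a continuous $r:\Gal_K\to\GL_n(\TT)$ with the following property. Each element of degree at most $d$ in the centre of $U(\fg)$ acts on
\[
 \sH^\vee\otimes_{\TT[[H_2]]}\bigl(\cO(\TT^{\rm rig})\widehat\otimes D(H_2)\bigr)
\]
through a function on the generic fibre $\TT^{\rm rig}$ which is a polynomial of degree at most $d$ in the Sen weights of $r$. Here $D(H_2)$ is the distribution algebra.
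\item[(H3)] $\sH\cong\rho\otimes_\TT\bpi$ as a $\TT[\Gal_E\times G]$-module, where $\rho$ is a twist of the tensor induction of $r$ from $K$ to $E$, and $\bpi$ is a $\TT[G]$-module.
\end{enumerate}
By (H1) and the Hochschild--Serre spectral sequence, $\sH^\vee$ is finite free over $\Z_p[[H_2]]$. So is its summand $\bpi^\vee$, on which $\TT$ acts faithfully.

For the varieties of \cite{HT01}, (H1) holds if the global residual representation is generic at an auxiliary split prime \cite[Thm.~1.1]{CS17}. If it is also absolutely irreducible, (H2) follows from \cite[Thm.~1.1 and its proof]{DPS25}. If moreover it is not induced, the rational cohomology is a sum of specializations of the global representation \cite[Prop.~VII.1.8]{HT01}, \cite[Thm.~2.25]{FN19}. Then (H3) follows from \cite[Prop.~5.4]{Sch18}, as in \cite[\S~2]{Liu21}.

\section{The Casimir condition}\label{sec:casimir}

We attach a set of characters of $\fg$ to a mod $p$ Iwasawa module, and show that these characters are nilpotent for $\bpi[\fm]^\vee$.

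\subsection{Asymptotic degrees}

Let $\Z_p[\fg]$ be the group ring of the abstract additive group $\fg$, with basis $e^X$. The ring $\F_p[\fg]$ is perfect, and $W(\F_p[\fg])$ is the $p$-adic completion of $\Z_p[\fg]$. For $f=\sum c_Xe^X$ and large $j$, put
\[
 f^{(j)}=\sum c_X\exp(p^jX)\in\Lambda.
\]
We work either modulo $p$, with (F1) or (F2), or with (F1) in characteristic zero. In the last case we fix $\lambda>0$, and give $p$ the weight $\lambda p^j$ when considering $f^{(j)}$. A sequence indexed by $j$ is \emph{negligible} if its degree divided by $p^j$ tends to infinity.

\begin{lemma}\label{lem:asymptotic}
Let $M$ be a finitely generated $\Lambda$-module.
\begin{enumerate}
\item[(i)] The sequence $(ff')^{(j)}-f^{(j)}f'^{(j)}$ is negligible.
\item[(ii)] If $Mf^{(j)}\subseteq\Fil^{ap^j}M$ for large $j$, then $(\Fil^bM)f^{(j)}\subseteq\Fil^{b+ap^j-o(p^j)}M$, uniformly in $b$.
\end{enumerate}
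\end{lemma}

\begin{proof}
An element $h\in H_{j+l}$ is a $p^{j+l-m}$th power in $H_m$. The binomial theorem gives
\[
 \deg(h-1)\geq\min_{0\leq i\leq j+l-m}\bigl((j+l-m-i)\lambda p^j+cp^i\bigr)
\]
with $c>0$; modulo $p$ only the last term occurs. Thus $h-1$ is negligible if $l\to\infty$ with $j$. This proves (i), as $\exp(p^jX)\exp(p^jY)\exp(-p^j(X+Y))\in H_{2j-O(1)}$.

For (ii), put $l=\lceil j/2\rceil$ and $x_i'=g_i^{p^l}-c_i^{p^l}$. For large $j$ its symbol is that of $x_i^{p^l}$. Hence each element of $\Fil^bM$ is a convergent sum of terms $m'\mu$, where $m'\in M$ and $\mu$ is a monomial of weight at least $b-O(p^l)$ in $p$, the variables of $A$, and the $x_i'$. The group commutator of $g_i^{p^l}$ and $\exp(p^jX)$ lies in $H_{j+l-O(1)}$. So $[x_i',f^{(j)}]$ is negligible, and we may move $f^{(j)}$ past $\mu$.
\end{proof}

Define
\[
 \nu_M(f)=\liminf_{j\to\infty}\ p^{-j}\sup\{a:Mf^{(j)}\subseteq\Fil^aM\}\in[0,\infty].
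\]
By the lemma, $\nu_M(ff')\geq\nu_M(f)+\nu_M(f')$. Also $\nu_M(f+f')\geq\min(\nu_M(f),\nu_M(f'))$. Modulo $p$ we have $(f^p)^{(j)}=f^{(j+1)}$, so $\nu_M(f^p)=p\nu_M(f)$.

\begin{definition}\label{def:casimir}
Let $M$ be a finitely generated $\F_p[[H_2]]$-module with the $\mathfrak a_2$-adic filtration. A character $\chi$ \emph{occurs} in $M$ if, for some $c>0$, we have $v(\chi(f))\geq c\,\nu_M(f)$ for all $f\in\F_p[\fg]$. We say that $M$ satisfies the \emph{Casimir condition} if all characters occurring in it are nilpotent.

Let $\cC$ be the category of admissible smooth $\Z_p[G]$-modules with a finite $G$-stable filtration whose graded pieces are killed by $p$ and have duals satisfying the Casimir condition.
\end{definition}

This condition replaces the condition $J^N\gr M=0$ of \cite{Sor26,Zhao26}. The function $\nu_M$ can only increase on passing to a quotient of $M$ or, by Artin--Rees, to a submodule. Hence $\cC$ is stable under subquotients and extensions.

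\subsection{Nilpotence}

Put $A=\Z_p[[T]]$. A series $\sum c_\alpha T^\alpha\in\Q_p[[T]]$ has \emph{order at most $d$} if $|c_\alpha|=O((1+|\alpha|)^d)$. For a Casimir polynomial $P$, let $\zeta_P\in U(\fg)$ be its symmetrization, which is central. Let $\Lambda^{\rm an}$ be the ring of series in $T$ and the $x_i$ of (F1) that converge on the open unit polydisc. It is the distribution algebra of $\Z_p^g\times H_2$.

\begin{proposition}\label{prop:nilpotence}
Let $M$ be a finitely generated $A[[H_2]]$-module without $p$-torsion. Suppose that, for each Casimir polynomial $P$ of degree $d$, the module $M\otimes_\Lambda\Lambda^{\rm an}$ is killed by an element
\[
 \zeta_P^e+\gamma_1\zeta_P^{e-1}+\cdots+\gamma_e,
\]
where $\gamma_l\in\Q_p[[T]]$ has order at most $ld$. Then $M/(p,T)M$ satisfies the Casimir condition.
\end{proposition}

\begin{proof}
Scale $P$ to have coefficients in $\Z_p$ as a polynomial in the $X_l$, and put
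\[
 P_i=P(e^{p^iX_1}-1,\ldots,e^{p^iX_{d_0}}-1)\in\Z_p[\fg].
\]
We use (F1). Write $\nu$ for the function attached to $M$, which depends on $\lambda$ and $\tau$. Write $\bar\nu$ for the one attached to $M/pM$, which depends only on $\tau$.

\emph{Step 1. For large $j$, multiplication by $p$ on $M$ raises degrees by exactly $\lambda p^j$.} Write $M=\Lambda^a/\mathcal R$. Choose finitely many elements of the image $\overline{\mathcal R}\subseteq(\Lambda/p)^a$ whose symbols generate $\gr\overline{\mathcal R}$, and lift them to $\mathcal R$. Once the weight of $p$ exceeds their degrees, the lifts have the same degrees. So $\mathcal R\cap\Fil^b$ surjects onto $\overline{\mathcal R}\cap\Fil^b$ for every $b$. If $pm'$ is represented by an element of $\Fil^b\Lambda^a$, we can therefore choose this representative divisible by $p$. Its quotient by $p$ represents $m'$, since $M$ is torsion-free, and has degree at least $b-\lambda p^j$.

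Thus $\nu(pf)=\lambda+\nu(f)$. Moreover, $M$ embeds, preserving degrees, in the completion of $M[1/p]$. This completion is a module over the completion $\widehat\Lambda$ of $\Lambda[1/p]$. As $\Lambda^{\rm an}$ maps to $\widehat\Lambda$, the assumed relation holds on $M$ inside this completion.

\emph{Step 2. A formula for $\nu$.} The function $\nu$ extends by continuity to $W(\F_p[\fg])$. If $\bar f$ is the reduction of $f$, then $\bar\nu(\bar f)\geq\nu(f)\geq\min(\bar\nu(\bar f),\lambda)$. Applying the second inequality to $p$-power roots gives $\nu([f_0])=\bar\nu(f_0)$ for $f_0\in\F_p[\fg]$. Consequently
\begin{equation}\label{eq:gauss}
 \nu\Bigl(\sum_ap^a[f_a]\Bigr)=\min_a\bigl(a\lambda+\bar\nu(f_a)\bigr)
\end{equation}
whenever the finite numbers on the right are distinct. This excludes countably many $\lambda$. We fix $\lambda$ such that \eqref{eq:gauss} holds for every $P_i^e$ and every $\tau$.

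\emph{Step 3. The estimate.} Below, $c$ denotes constants independent of $i$, $j$ and $\tau$. The series $X_l=p^{-2}\log(1+x_l)$ gives $\deg(p^jX_l)\geq-cp^j$ in $\widehat\Lambda$. Hence $\deg(p^{jd}\zeta_P)\geq-cp^j$. For large $i$, the exponential series gives
\[
 \deg\bigl(\exp(p^{i+j}X_l)-1-p^{i+j}X_l\bigr)\geq(2\lambda i-c)p^j.
\]
By Lemma~\ref{lem:asymptotic}(i), the order of the factors in $P_i^{(j)}$ affects only negligible terms. Thus, for large $j$,
\[
 \deg\bigl(P_i^{(j)}-p^{(i+j)d}\zeta_P\bigr)\geq((d+1)\lambda i-c)p^j.
\]
The bound on the order of $\gamma_l$ gives
\[
 \deg(p^{jld}\gamma_l)\geq\min_\alpha\Bigl(\tau|\alpha|-\lambda ld\,p^j\log_p\frac{1+|\alpha|}{p^j}\Bigr)-cp^j
 \geq(\lambda\log_p\tau-c)p^j-\tau.
\]
By the assumed relation, $M(p^{jd}\zeta_P)^e$ has degree at least $(\lambda\log_p\tau-c)p^j-\tau$. Taking $\tau=p^i$, we obtain
\begin{equation}\label{eq:casimir-estimate}
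 \nu(P_i^e)\geq\lambda ide+\lambda i-c.
\end{equation}

\emph{Step 4. Conclusion.} Let $\chi$ occur in $M/(p,T)M$. After rescaling $v$, we have $v(\chi(f))\geq\bar\nu(f)$ for every $f$ and $\tau$. Let $v_\lambda(\sum p^a[\alpha_a])=\min(a\lambda+v(\alpha_a))$ be the Gauss valuation. It is multiplicative, and it is finite on nonzero sections of $\cO(d)$ \cite[Ch.~1]{FF18}. By \eqref{eq:gauss} and \eqref{eq:casimir-estimate},
\[
 v_\lambda\bigl(p^{-id}[\chi](P_i)\bigr)\geq(\lambda i-c)/e\longrightarrow\infty,
\]
where $[\chi](e^X)=[\chi(X)]$. Since $p^{-i}([\alpha]^{p^i}-1)\to\log[\alpha]$, the elements $p^{-id}[\chi](P_i)$ tend to $P(\log[\chi])$. So $P(\log[\chi])=0$.
\end{proof}

\subsection{Growth of Sen weights}

To apply the proposition we need a quantitative form of Sen's theory. In this subsection $v_p(p)=1$.

\begin{lemma}\label{lem:sen}
Let $K'/\Q_p$ be finite. There is a constant $c$ with the following property. If $\kappa/\Q_p$ is finite and a continuous $r':\Gal_{K'}\to\GL_n(\cO_\kappa)$ satisfies $v_p(r'-1)\geq\beta$, with $0<\beta\leq1$, then its Sen weights have absolute value at most $c/\beta$.
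\end{lemma}

\begin{proof}
Enlarge $K'$ so that its cyclotomic extension $K_\infty=\bigcup K_j$ is a totally ramified $\Z_p$-extension. Let $\gamma$ be a generator of its Galois group, let $\varpi_j$ be a uniformizer of $K_j$, and let $R_j:\widehat K_\infty\to K_j$ be the normalized trace. We claim that, for a constant $c$ and all large $j$,
\begin{align*}
 v_p((\gamma-1)a)&\geq v_p(a)+c^{-1}p^{-j}&&(a\in K_j),\\
 v_p(R_ja)&\geq v_p(a)-cp^{-j}&&(a\in\widehat K_\infty),\\
 v_p((\gamma-1)a)&\leq v_p(a)+cp^{-j}&&(a\in\ker R_j).
\end{align*}
The first holds because $K_j/K'$ is totally wildly ramified. The second follows by summing Tate's estimates for the traces of $K_{l+1}/K_l$ over $l\geq j$ \cite[\S~3.1]{Tat67}. By the second, it suffices to prove the third for $a\in K_{j+1}\cap\ker R_j$. Write $a=a'-R_ja'$ with $a'\in\sum_{0<i<p}K_j\varpi_{j+1}^i$. Let $i_l$ be the lower ramification break of $\gamma^{p^l}$ on $K_j$. It is independent of $j>l$ and tends to infinity with $l$. As $v_p(a')/v_p(\varpi_{j+1})$ is prime to $p$, the operator $\gamma^{p^l}-1$ raises the valuation of $a'$ by exactly $i_lv_p(\varpi_{j+1})$. It raises that of $R_ja'$ by at least $p$ times this amount. For a fixed large $l$ there is thus no cancellation, and
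\[
 v_p((\gamma-1)a)\leq v_p((\gamma^{p^l}-1)a)\leq v_p(a)+i_lv_p(\varpi_{j+1}).
\]

These estimates persist on $\widehat K_\infty\otimes_{\Q_p}\kappa$ with the tensor product norm. We now apply Sen's successive approximations, as in \cite[\S~3.2]{BC08}. Almost \'etale descent gives a basis of $\Cp\otimes_{\Q_p}r'$ fixed by $\Gal_{K_\infty}$, in which $\gamma$ has a matrix $\Gamma$ with $v_p(\Gamma-1)\geq\beta/2$. Choose the least large $j$ with $8cp^{-j}<\beta$. By the last two estimates, a further change of basis makes $\Gamma$ a matrix over $K_j\otimes\kappa$ with $v_p(\Gamma-1)\geq\beta/4$. By the first, the eigenvalues $\mu$ of the $\kappa$-linear operator $\Gamma\gamma$ on $(K_j\otimes\kappa)^n$ satisfy $v_p(\mu-1)\geq c'\beta$, with $c'>0$ constant. Thus $|\log\mu|=O(1/\beta)$. The Sen weights are the numbers $\log\mu/\log\chi_{\rm cyc}(\gamma)$.
\end{proof}

\begin{corollary}\label{cor:casimir}
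Under {\rm(H1)--(H3)}, $\bpi[I]$ belongs to $\cC$ for every open ideal $I\subset\TT$, and $\bpi[\fm]^\vee$ satisfies the Casimir condition.
\end{corollary}

\begin{proof}
For each minimal prime $\mathfrak q$ of the $\Z_p$-flat ring $\TT$, choose elements $T^{\mathfrak q}$ of $\fm$ such that $\Z_p[[T^{\mathfrak q}]]\to\TT/\mathfrak q$ is finite and injective. Let $T$ be a list of generators of $\fm$ which contains them all.

Let $\zeta$ be the function by which $\zeta_P$ acts. Consider its characteristic polynomial for $(\TT/\mathfrak q)^{\rm rig}$ over the open polydisc with coordinates $T^{\mathfrak q}$. The coefficients are analytic because $\Z_p[[T^{\mathfrak q}]]$ is normal. At a point with $v_p(T^{\mathfrak q})\geq\beta$, where $\beta\leq1$, all of $\fm$ has valuation at least a constant times $\beta$. Apply Lemma~\ref{lem:sen} over a field trivializing $r$ modulo $\fm$. It shows that the $l$th coefficient is $O(\beta^{-ld})$ at such points. By Cauchy's inequalities it has order at most $ld$.

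A power of the product of these polynomials kills $\zeta$. So Proposition~\ref{prop:nilpotence} applies to $M=\bpi^\vee$. Finally, $\fm^aM/\fm^{a+1}M$ is a quotient of a finite sum of copies of $M/\fm M$.
\end{proof}

\section{Finiteness and faithfulness}\label{sec:local}

Until Section~\ref{subsec:faithful}, $\pi$ is an admissible smooth representation of $G$ over $\Z/p^k$, and $M=\pi^\vee$.

\subsection{Microlocalization at a Whittaker character}\label{subsec:micro}

Use (F2) with $m\geq k$. Let $Q$ be the completion of $(\Lambda/p^k)[1/Z]$, and let $M_Q$ be the completion of $M[[Z]][1/Z]$. The functor $M\mapsto M_Q$ is exact. Let $Q_N\subset Q$ be the closed subring generated by $A_Z=(\Z/p^k)((Z))$ and $N_m$. It is noetherian, since its associated graded ring is.

Put $\mathbf R=L^{\rm perf}[\fg]$. Let $\mathcal P(\beta,\delta)$ be the set of multiplicative semivaluations on $\mathbf R$ which extend $v$ and satisfy
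\[
 v(e^X-1)\geq\beta\quad(X\in\fg_0),\qquad
 v(e^{X_i}-\chi_0(X_i))\geq\delta\quad(i\in I^+).
\]
It is compact for pointwise convergence, and its points come from characters. The nilpotent characters form a closed subset. Indeed, $\exp(-v_\lambda(P(\log[\chi])))$ is the uniform limit of the continuous functions $\exp(-v_\lambda(p^{-id}[\chi](P_i)))$.

Suppose that $\beta\notin\Z[1/p]$. The characters $u\chi_0$ have values in $L^{\rm perf}$, so $v(u\chi_0(X_i)-1)\ne\beta$. By Lemma~\ref{lem:slice} and compactness, for large $\delta$ every nilpotent $\chi\in\mathcal P(\beta,\delta)$ satisfies
\begin{equation}\label{eq:good}
 v(\chi(X_i)-1)>\beta\qquad(i\in I^-).
\end{equation}
From now on $\beta$ and $\delta$ are always chosen in this way; $\beta$ may be arbitrarily small.

When $k=1$ we identify $Z$ with $z$. For $f=\sum c_Xe^X\in\mathbf R$ and large $j$, put $f^{(j)}=\sum c_X^{p^j}\exp(p^jX)\in Q$, and set
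\[
 \nu_Q(f)=\liminf_j\ p^{-j}\sup\{a:(\Fil^bM_Q)f^{(j)}\subseteq\Fil^{a+b}M_Q\text{ for all }b\}.
\]
By Lemma~\ref{lem:asymptotic}(i), this defines a seminorm on $\mathbf R$, with $\nu_Q(f^p)=p\nu_Q(f)$. Let $\Sigma\subseteq\mathcal P(\beta,\delta)$ be its Berkovich spectrum. The spectral radius formula \cite[Thm.~1.3.1]{Ber90} gives
\begin{equation}\label{eq:spectral}
 \nu_Q(f)=\min_{\chi\in\Sigma}v(\chi(f)).
\end{equation}
We have $M\mathfrak a_2^l\subseteq\Fil^{cl-O(1)}M[[Z]]$ for some $c>0$. So Lemma~\ref{lem:asymptotic}(ii) gives $\nu_Q\geq c\,\nu_M$ on $\F_p[\fg]$. Thus every $\chi\in\Sigma$ occurs in $M$.

\begin{proposition}\label{prop:finite}
If $\pi\in\cC$, then $M_Q$ is finitely generated over $Q_N$.
\end{proposition}

\begin{proof}
By exactness we may assume that $k=1$ and that $M$ satisfies the Casimir condition. By \eqref{eq:good} and \eqref{eq:spectral}, $\nu_Q(e^{X_i}-1)>\beta$ for $i\in I^-$. Now $(e^{X_i}-1)^{(j)}=x_i^{p^{j-m}}$ has weight $\beta p^j$. Hence the symbol of $x_i$ is nilpotent on $\gr M_Q$. So $\gr M_Q$ is finite over $\gr Q_N$, and generators lift by completeness.
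\end{proof}

\subsection{Whittaker vectors}

Let $R$ be a perfectoid $C_0$-algebra, with spectral valuation $v$. On $W_k(R)$ put $v(\sum p^a[\alpha_a])=\min v(\alpha_a)$. We consider continuous linear maps $w:M\to W_k(R)$, with $(gw)(m')=w(m'g)$ and $v(w)=\inf v(w(M))$. Formula \eqref{eq:star} with $\eta=\psi$ defines $*$ and $\Phi$ on them, and $v(\Phi w)=pv(w)$.

For $c>0$, call $w$ \emph{$c$-analytic} if
\[
 v((h-1)w)\geq cp^j\qquad\text{for all large $j$ and all }h\in H_j.
\]
These are the super-H\"older vectors of \cite{BR22}. Modulo $p^k$, the $kd_0p^{j-m}$th power of $\mathfrak a_m$ lies in the ideal generated by $H_j-1$. So a $c$-analytic $w$ satisfies
\begin{equation}\label{eq:mahler}
 v(w(M\mathfrak a_m^l))\geq\frac{c}{pkd_0}\,p^ml\qquad(l\gg0).
\end{equation}
Let $\Wh(\pi,R)$ be the module of $w$ which are $c$-analytic for some $c$ and fixed under $*$ by an open subgroup of $N$. It is stable under $N$ and $\Phi^{\pm1}$. Let $\Wh_Q(\pi,R)$ consist of its elements that extend continuously and $A_Z$-linearly to $M_Q$, where $Z$ acts on $W_k(R)$ by $[z]$. We omit $R$ when $R=C_0$.

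\begin{lemma}\label{lem:wh}
\begin{enumerate}
\item[(i)] If $w\in\Wh(\pi,R)$ is $c$-analytic and $\beta\leq c/(pkd_0)$, then $w\in\Wh_Q(\pi,R)$.
\item[(ii)] If $w\in\Wh(\pi,R)$, then $\Phi^aw$ is $p^{-k}$-analytic for all large $a$.
\item[(iii)] The functor $\Wh$ is exact on the objects of $\cC$ killed by $p^k$. For such $\pi$, the $W_k(C_0)$-module $\Wh_Q(\pi)^{N_m}$ has finite length, and $\Wh(\pi,R)=\Wh(\pi)\otimes_{W_k(C_0)}W_k(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in I^+$ we have $x_iw=[\psi(g_i)](g_i*w-w)$. The group $N_m$ acts on the span of the orbit of $w$ through a finite $p$-group. Hence almost all monomials in these $x_i$ kill $w$, and the others send it to $c$-analytic vectors. By \eqref{eq:mahler}, $v(w(\Fil^aM[[Z]]))\geq a-O(1)$. This proves (i).

Let $w$ be $c$-analytic. Since $s^{-1}\overline B_js\subseteq\overline B_j$, we have $v((h-1)\Phi^aw)\geq cp^{a+j}$ for $h\in\overline B_j$ and large $j$. For large $j$, an element $u\in N_j$ acts on $\Phi^aw$ by $[\psi(u)]$, and $v([\psi(u)]-1)\geq p^{j-k+1}$. This proves (ii).

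Let $\fj\subset Q_N$ be the ideal generated by the $x_i$, $i\in I^+$, so that $Q_N/\fj=A_Z$. By Proposition~\ref{prop:finite}, each $M_Q/M_Q\fj^a$ has finite length over $A_Z$, and linear maps out of it are continuous. The action $*$ of $N_m$ on these maps is unipotent, hence smooth. Every continuous linear map on $M_Q$ is analytic, since $\deg(h-1)\geq\beta p^{j-k}$ in $Q$ for $h\in H_j$. Therefore
\begin{equation}\label{eq:whq}
 \Wh_Q(\pi,R)=\varinjlim_a\Hom_{A_Z}(M_Q/M_Q\fj^a,W_k(R)),
\end{equation}
and the term $a=1$ is the module of $N_m$-invariants.

Ordered by decreasing height of the roots, the generators of $\fj$ form a centralizing sequence. So $\fj$ has the Artin--Rees property \cite[4.2.7]{MR01}. The ring $A_Z$ is artinian local with maximal ideal $(p)$, and $W_k(R)$ is free over it, hence injective. Thus \eqref{eq:whq} is exact in $\pi$ and commutes with the flat extension $W_k(C_0)\to W_k(R)$. By (i), any finite subset of $\Wh(\pi,R)$ lies in $\Wh_Q(\pi,R)$ for all small $\beta$. This proves (iii).
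\end{proof}

Put $\mathbf D(\pi)=\cH^0(N,\Wh(\pi))$. The next proposition decomposes a Whittaker vector according to the characters $u\chi_0$.

\begin{proposition}\label{prop:imprimitivity}
Suppose that $k=1$ and that $M$ satisfies the Casimir condition. Then there is an $N$-equivariant isomorphism
\[
 \Wh(\pi)\cong C_c^\infty(N,\F_p)\otimes\mathbf D(\pi).
\]
\end{proposition}

\begin{proof}
Let $w\in\Wh_Q(\pi)$, and let $v_Q$ be the valuation of the Banach space of continuous linear maps $M_Q\to C_0$. We first prove that, for $f\in\mathbf R$,
\begin{equation}\label{eq:decay}
 v(u\chi_0(f))>0\text{ for all }u\in N[\beta]
 \quad\Longrightarrow\quad\liminf_jp^{-j}v_Q(f^{(j)}w)>0.
\end{equation}
Let $\mathfrak s\subset\mathbf R$ be the ideal generated by the $e^X-\chi_0(X)$ for $X\in\mathfrak n$. For large $j$, the element $(e^X-\chi_0(X))^{(j)}$ kills $w$. So $f'^{(j)}w$ is negligible for $f'\in\mathfrak s$. By Lemma~\ref{lem:slice}, the spectrum of the quotient seminorm on $\mathbf R/\mathfrak s$ lies in $N[\beta]\chi_0$. By the spectral radius formula, $f^{p^a}=f'+f''$ for some $a$, with $f'\in\mathfrak s$ and $\nu_Q(f'')>0$. Since $(f^{p^a})^{(j)}=f^{(j+a)}$, this proves \eqref{eq:decay}.

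Let $\phi\in C_c^\infty(N,\F_p)$. The functions $u\mapsto u\chi_0(f)$ form an algebra separating the points of $N$. By the nonarchimedean Stone--Weierstrass theorem \cite{Kap50}, we can choose $f$ with $v(u\chi_0(f)-\phi(u))>0$ on any given compact set containing $N[\beta]$. Applying \eqref{eq:decay} to $f^p-f$ shows that
\[
 \phi\cdot w=\lim_jf^{(j)}w
\]
exists for $v_Q$, with error of valuation at least $cp^j$ for some $c>0$. By \eqref{eq:decay} it is independent of $f$, and hence of $Q$. It is additive in $\phi$, and equals $w$ if $\phi=1$ on $N[\beta]$. Conjugating $f$ by $u\in N$ gives
\[
 u*(\phi\cdot w)=\phi(u^{-1}\,\cdot\,)\cdot(u*w).
\]
In particular $\phi\cdot w$ is smooth for $*$, so it lies in $\Wh_Q(\pi)$.

Let $f'$ approximate a second function $\phi'$. The degree of $f^{(j)}$ is at least $-c'p^j$. So, for a fixed large $a$, the sequence $f^{(j)}(\phi'\cdot w-f'^{(j+a)}w)$ tends to zero. As $ff'^{p^a}$ approximates $\phi\phi'$, we get $\phi\cdot(\phi'\cdot w)=(\phi\phi')\cdot w$.

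Thus $\Wh(\pi)$ is a nondegenerate $C_c^\infty(N,\F_p)$-module with a compatible smooth action of $N$. It is the space of compactly supported sections of an $N$-equivariant sheaf on $N$. Let $\mathbf D$ be the stalk at $1$. The map $w\mapsto(u\mapsto(u^{-1}*w)_1)$ to $C_c^\infty(N,\mathbf D)$ is bijective on stalks, hence bijective. Finally, summation over $N'\backslash N$ identifies $\cH^0(N,C_c^\infty(N,\mathbf D))$ with $\mathbf D$.
\end{proof}

\subsection{Frobenius invariants}

\begin{lemma}\label{lem:lift}
Reduction modulo $W_k(R^{\circ\circ})$ gives an isomorphism
\[
 (\Wh(\pi,R)^{N_0})^{\cU=1}\cong V_\psi(\pi,R).
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:fixed}, and identify $\pi\otimes\BB(R)$ with the continuous linear maps $M\to\BB(R)/p^k$. An element $w$ of the kernel has $v(w)>0$ by compactness of $M$, and $v(w)=v(\cU w)\geq pv(w)$. So $w=0$.

As $\BB(R)/p^k$ is free over $\Z/p^k$, an element of the target lifts to a continuous $w_0:M\to W_k(R)$. Choose coset representatives and put
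\[
 w_a=\sum_{u\in N_0/s^aN_0s^{-a}}u*\Phi^aw_0.
\]
There is $c>0$ with $v(w_1-w_0)\geq c$ and $v(u*w_0-w_0)\geq c$ for all $u\in N_0$. Up to terms of valuation at least $cp^a$, the vector $w_a$ is then independent of the representatives, invariant under $N_0$, and equal to $w_{a+1}$. The limit $w$ is a lift fixed by $N_0$ and $\cU$.

It remains to show that $w$ is analytic. Choose $l$ such that $v((h-1)w)\geq1$ for $h\in H_l$, and $v([\psi(u)]-1)+v(w)\geq1$ for $u\in N_l$. Let $h\in H_{l+a}$. For $u\in N_0$ write $hu=uu_1\bar b$, with $u_1\in N_{l+a}$ and $\bar b\in\overline B_{l+a}$. Both $\bar b$ and the scalar $[\psi(u_1)]$ fix $\Phi^aw$ up to valuation $p^a$. To this precision,
\[
 hw=h\sum_uu*\Phi^aw\equiv\sum_u(uu_1)*\Phi^aw.
\]
Put $J=N_0H_l$. Then $J\cap s^aJs^{-a}=s^aN_0s^{-a}\,\overline B_l$, and $J/(J\cap s^aJs^{-a})=N_0/s^aN_0s^{-a}$. The map $u\mapsto uu_1$ is the permutation of this set induced by $h$. So the last sum is $w$, and $v((h-1)w)\geq p^a$.
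\end{proof}

\begin{theorem}\label{thm:local}
The functor $V$ is exact on $\cC$ and takes finite values. For $\pi\in\cC$ and $S=\Spa(R,R^+)$ affinoid perfectoid over $C_0$, the module $V_\psi(\pi,R)$ is the module of locally constant functions $S\to V(\pi)$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:imprimitivity} and Lemma~\ref{lem:wh}(iii) give $H^1(N',\Wh(\pi))=0$ for $\pi\in\cC$ and $N'\subset N$ compact open. Hence $\mathbf D$ is exact.

Fix $Q$ with $\beta\leq p^{-k}/(pkd_0)$, and let $w$ represent a class in $\mathbf D(\pi)$. By Lemma~\ref{lem:wh}, $\Phi^aw\in\Wh_Q(\pi)$ for large $a$. It represents a class at a level contained in $N_m$, so this class comes from $\Wh_Q(\pi)^{N_m}$. Since $\Phi$ is semilinear and bijective, the length of $\mathbf D(\pi)$ is at most that of $\Wh_Q(\pi)^{N_m}$, which is finite.

As $C_0$ is algebraically closed, taking $\Phi$-invariants is an exact equivalence from finite length $W(C_0)$-modules with a bijective $\varphi$-semilinear map to finite $\Z_p$-modules. By Lemma~\ref{lem:lift} and \eqref{eq:fixed}, $V(\pi)=\mathbf D(\pi)^{\Phi=1}$. By the same results and Lemma~\ref{lem:wh}(iii),
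\[
 V_\psi(\pi,R)=(\mathbf D(\pi)\otimes W_k(R))^{\Phi=1}=(V(\pi)\otimes W_k(R))^{\varphi=1}.
\]
The last module consists of the locally constant functions $S\to V(\pi)$.
\end{proof}

\subsection{Faithfulness}\label{subsec:faithful}

Let $\TT$ be a complete noetherian local $\Z_p$-algebra with finite residue field. Let $M$ be the dual of a smooth $\TT[G]$-module in which every vector is killed by a power of $\fm$. Suppose that $M$ is finitely generated over $\Z_p[[H_2]]$ and that $M/\fm M$ satisfies the Casimir condition. Put
\[
 \cV(M)=\varprojlim_aV\bigl((M/\fm^aM)^\vee\bigr)^\vee.
\]
By left exactness, $\cV(M)/I\cV(M)$ is dual to $V((M/IM)^\vee)$ for every open ideal $I$. By Theorem~\ref{thm:local} and Nakayama's lemma, $\cV(M)$ is finitely generated over $\TT$.

\begin{lemma}\label{lem:nonzero}
If there is a nonzero $H_2$-linear continuous map $M\to\F_p[[H_2]]$, then $\cV(M)\ne0$.
\end{lemma}

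\begin{proof}
We may replace $M$ by $M/pM$ and take $k=1$. Consider the functions on $H_2=\overline B_2N_2$ of the form $\bar bu\mapsto\psi(u)\phi(\bar bu)$, with $\phi$ locally constant. They are dense in the continuous $C_0$-valued functions. Under right translation they are analytic and smooth for $*$. Integrating one of them gives a nonzero $w\in\Wh(M^\vee)$.

Let $T$ be a list of generators of $\fm$. A power of $\fm$ maps $M$ into $M\mathfrak a_2$. So \eqref{eq:mahler} gives $v(w(MT^\alpha))\geq c|\alpha|$ for large $|\alpha|$, with $c>0$. Fix $Q$ with $2\beta\leq1/(p^2d_0)$. For large $a$, choose a nonzero $N_m$-invariant vector $w_a$ in the span of $N_m*\Phi^aw$. It is $p^{-1}$-analytic by Lemma~\ref{lem:wh}(ii). Hence
\begin{equation}\label{eq:hecke-decay}
 v(w_a(MT^\alpha\mathfrak a_m^l))\geq\max(cp^a|\alpha|,\ 2\beta p^ml)-O_a(1).
\end{equation}

Now adjoin the variables $T$ to (F2), with weight $\tau$. By the proof of Proposition~\ref{prop:finite}, there is $e$ such that, for $i\in I^-$, the element $(Zx_i)^e$ maps generators of $(M/\fm M)[[Z]]$ to elements of degree greater than its weight. If $\tau$ exceeds this weight, the same holds in $M[[Z]]$. Fix such a $\tau$. The quotient $\mathcal M$ of the completion of $M[[Z]][1/Z]$ by $\fj$ is then a finite module over the Tate algebra $L\langle T/z^\tau\rangle$, and
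\[
 \mathcal M/T\mathcal M=(M/\fm M)_Q/(M/\fm M)_Q\,\fj.
\]

Suppose that this quotient is zero. Then $\mathcal M$ is killed by a series $h$ with constant term $1$. It is invertible in $L\langle T/z^{\tau'}\rangle$ for some $\tau'\geq\tau$. Take $cp^a\geq2\tau'$. By \eqref{eq:hecke-decay}, $w_a$ extends to $\mathcal M$. Also, for $m'\in M$, the functional $f\mapsto w_a(m'f)$ extends continuously to $L\langle T/z^{\tau'}\rangle$. It kills the multiples of $h$, so it is zero. This contradicts $w_a\ne0$.

Hence $\Wh((M/\fm M)^\vee)\ne0$ by \eqref{eq:whq}. By Proposition~\ref{prop:imprimitivity}, $\mathbf D$, and therefore $V$, does not vanish on $(M/\fm M)^\vee$.
\end{proof}

\begin{theorem}\label{thm:faithful}
If $M$ is free over $\Z_p[[H_2]]$ and faithful over $\TT$, then $\cV(M)$ is a finitely generated faithful $\TT$-module.
\end{theorem}

\begin{proof}
Let $0\ne a\in\TT$. The submodule $aM$ of the free module $M$ has a nonzero map to $\Z_p[[H_2]]$. After division by a power of $p$, this map is nonzero modulo $p$. So $\cV(aM)\ne0$ by Lemma~\ref{lem:nonzero}. Multiplication by $a$ factors as
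\[
 \cV(M)\longrightarrow\cV(aM)\longrightarrow\cV(M).
\]
The first map is surjective. By the Artin--Rees lemma for the centrally generated ideal $\fm$, the topology induced on $aM$ is its $\fm$-adic topology. The second map is therefore injective, by the exactness in Theorem~\ref{thm:local}. Thus $a\cV(M)\ne0$.
\end{proof}

\section{Exchanging the two Galois actions}\label{sec:exchange}

This section is independent of the previous two. We prove the following theorem.

\begin{theorem}\label{thm:exchange}
Assume {\rm(H1)}. For affinoid open subsets $S=\Spa(R,R^+)$ of $\cS^\circ$ there are $\TT$-linear isomorphisms
\[
 V_{\psi_x}(\sH[p^k],R)\cong V_\psi(\sH[p^k],R),
\]
compatible with restriction in $S$ and with change of $k$. For $g\in W_E$, they carry $\mathsf d(g)\otimes g$ on the left to $g\otimes g$ on the right.
\end{theorem}

\subsection{Whittaker cohomology}

Fix $S$ and $k$. On a diamond over $S$, write $\BB$ for the \'etale sheaf whose value on an affinoid perfectoid $\Spa(R',R'^+)$ is $\BB(R')/p^k$. We use the \'etale cohomology of \cite{Sch17}. The sheaf $\BB$ is acyclic on affinoid perfectoid spaces, since $\cO$ and $\cO^{\circ\circ}$ are. Its sections commute with cofiltered limits of such spaces, so it is compatible with quasi-pro-\'etale pullback.

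Let $k=1$, and let $Y$ be a spatial diamond over a geometric point $\Spa(C,C^+)$. Computing with an affinoid perfectoid hypercover gives
\begin{equation}\label{eq:base-change}
 H^i(Y_{R'},\BB)=H^i(Y,\BB)\otimes_{\cO_C}R'^\circ,\qquad
 H^i(Y,\BB)=\fm_C\otimes_{\cO_C}H^i(Y,\BB)
\end{equation}
for every affinoid perfectoid base change. In particular, we may replace $C^+$ by $\cO_C$. The sheaf $\BB$ is obtained from $\varinjlim_a\varpi^{-a}\cO^+/\cO^+$ by tensoring with $\fm_C$, where $\varpi$ is a pseudo-uniformizer. So the primitive comparison theorem \cite[Thm.~5.1]{Sch13}, \eqref{eq:base-change} and induction on $k$ give
\[
 H^i(Y_x,\BB)=\varinjlim_HH^i(\Sh_{H,\Cp},\Z/p^k)\otimes\BB(R),
\]
and likewise for $Y_y$.

Let $U\subseteq N$ be a closed subgroup acting on $Y$. For an equivariant sheaf $\mathcal F$ put
\[
 \cH^i(U,Y,\mathcal F)=\varinjlim_{U'}H^i([Y/U'],\mathcal F),
\]
the limit being along traces over the compact open subgroups $U'\subseteq U$. Let $\BB_\eta$ be $\BB$ with the action twisted by $[\eta]^{-1}$. By (H1) and the Hochschild--Serre spectral sequence,
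\begin{equation}\label{eq:whittaker-cohomology}
 \cH^q(N,Y,\BB_\eta)_\fm^{\Phi=1}=V_\eta(\sH[p^k],R)
 \qquad(Y=Y_x\text{ or }Y_y).
\end{equation}
We must therefore compare $(Y_x,\psi_y)$ with $(Y_y,\psi_x)$.

\subsection{Vanishing on the boundary}

Let $C$ be algebraically closed, with an untilt $C^\sharp$ defining a point $x\in\cX_C$. Let $U$ be a finite-dimensional $\Q_p$-vector space, and let $\cE'\supset U\otimes\cO$ be a vector bundle such that the quotient has length one and is supported at $x$. The sheaf $\widetilde U$ of global sections of $\cE'$ is an extension
\[
 0\longrightarrow U\longrightarrow\widetilde U\longrightarrow\mathbb A^1_{C^\sharp}\longrightarrow0.
\]

\begin{lemma}\label{lem:vanishing}
Let $k=1$, and let $\eta:U\to1+\fm_C$ be a continuous homomorphism such that $\log[\eta]:U\otimes\cO\to\cO(1)$ does not extend to $\cE'$. If $\widetilde U$ acts on a spatial diamond $Y$ over $C$, then $\cH^i(U,Y,\BB_\eta)=0$ for all $i$.
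\end{lemma}

\begin{proof}
By \eqref{eq:base-change} we may assume that $C$ is spherically complete. It suffices to prove the vanishing of
\[
 \mathcal Q=\varinjlim_{U'}H^a(U',H^b(Y,\BB)\otimes\eta^{-1}).
\]
By \eqref{eq:base-change}, $\mathcal Q=\fm_C\mathcal Q$, and the commutative group $\widetilde U(R')$ acts functorially on $\mathcal Q\otimes R'^\circ$. The subgroup $U$ acts by $\eta$, because $U'$ acts trivially on its own cohomology. Suppose that $\mathcal Q\ne0$. Choose $w\in\mathcal Q$ and $\varpi\in\fm_C$ with $\varpi w\ne0$. Since $C/\varpi\cO_C$ is injective, there is a linear map $\mu:\mathcal Q\to C/\varpi\cO_C$ with $\mu(w)=1$.

The group $\widetilde U$ is the universal cover of a one-dimensional $p$-divisible group, and its map to $\mathbb A^1$ is the logarithm \cite{SW13}. Use the exponential on a small disc and then divide by a power of $p$. This gives arbitrarily large closed discs $\mathbb D\subset\mathbb A^1$ around $0$, and affinoid perfectoid subgroups $\widetilde{\mathbb D}\subset\widetilde U$ which are torsors over $\mathbb D$ under compact open subgroups $U'\subset U$.

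On $\widetilde{\mathbb D}$, lift the matrix coefficient $g\mapsto\mu(gw)$ to a function $f$ in characteristic $p$. Then $|f(0)|=1$ and $|u^*f-\eta(u)f|\leq|\varpi|$ for $u\in U'$. The set $\{|f|\geq1\}$ is stable under $U'$. By the maximum principle it contains the fibre over the Gauss point. It therefore contains the preimage $\widetilde\Omega$ of the complement $\Omega$ of finitely many residue discs in $\mathbb D$, among which we include that of $0$. On $\widetilde\Omega$, the cocycle $c(u)=u^*f/(\eta(u)f)$ is congruent to $1$ modulo $\varpi$. Hence $\log c^\sharp$ is bounded in terms of $\varpi$ alone.

Approximate $f^\sharp$ by a unit $f_0$ fixed by an open subgroup of $U'$. On this subgroup, $\log c^\sharp+\log\eta^\sharp$ is the coboundary of $\log(f^\sharp/f_0)$. Restriction is injective on cohomology with coefficients in a $\Q$-vector space. So the class of $\log\eta^\sharp$ in $H^1_{\text{pro-\'et}}(\Omega,\widehat\cO)$ is that of $-\log c^\sharp$. This group is free over $\cO(\Omega)$ on the Kummer class $\kappa$ of the coordinate $\mathsf x$ of $\mathbb A^1$. The classes coming from $\widehat\cO^+$ have coefficients bounded by an absolute constant \cite[Lemmas~5.5 and~5.6]{Sch13}. Thus the coefficient of $\log\eta^\sharp$ is bounded independently of $\mathbb D$.

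We now compute this class. The map $\log[\eta]$ extends to $\cE'\to\cO(1)(x)$. Its composite with
\[
 \cO(1)(x)\longrightarrow\cO(1)(x)/\cO(1)(-x)\cong\BB_{\rm dR}^+/\Fil^2
\]
sends $U$ to $\Fil^1/\Fil^2$ by $\log\eta^\sharp$. By hypothesis it induces an isomorphism on the quotients $\mathbb A^1$. Up to a nonzero constant, our class is therefore that of the torsor of lifts of $\mathsf x$ to $\BB_{\rm dR}^+/\Fil^2$. The lift $[\mathsf x^\flat]$ on the Kummer cover shows that this class is $a\mathsf x\kappa$, with $a\ne0$ independent of $\mathbb D$. On $\Omega$, the absolute value $|\mathsf x|$ is the radius of $\mathbb D$. This is a contradiction for large $\mathbb D$.
\end{proof}

The kernel of $\sv$ at $x_\sigma$ defines the Hodge--Tate period map $\HT_\sigma:Y_x\to\PP^{n-1}$. Write $\PP^{i-1}$ for the space of lines in $\langle e_1,\ldots,e_i\rangle$. Let $\jmath:Y_x^\circ\to Y_x$ be the open subspace where no $\HT_\sigma$ lies in $\PP^{n-2}$. It is the locus where $\sv_1,\ldots,\sv_{n-1}$ span a subbundle of $\cE_a$.

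\begin{proposition}\label{prop:boundary}
The map $\cH^i(N,Y_x,\jmath_!\BB_{\psi_y})\to\cH^i(N,Y_x,\BB_{\psi_y})$ is an isomorphism for all $i$. The same holds with $x$ and $y$ exchanged.
\end{proposition}

\begin{proof}
Since $S\subset\cS^\circ$, the sections $b_i$ defining $\psi_y$ are invertible along $\Delta_x$. Likewise, the sections $b_1,\ldots,b_{n-2},t_xb'$ defining $\psi_x$ are invertible along $\Delta_y$. This is all we use, so we treat the first case. We may assume that $k=1$.

The restriction of $\BB$ to the complement of $Y_x^\circ$ has a finite resolution by its restrictions to the closed subspaces
\[
 \partial_\Xi=\{\HT_\sigma\in\PP^{n-2}\text{ for all }\sigma\in\Xi\},\qquad
 \varnothing\ne\Xi\subseteq\Hom_E(K,\Cp).
\]
Fix $\Xi$ and $\sigma\in\Xi$. Filtering further, it suffices to show that $\cH^*(N,Y_x,\mathcal F)=0$, where $\mathcal F$ is the extension by zero of $\BB_{\psi_y}$ from
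\[
 \partial_\Xi\cap\HT_\sigma^{-1}(\PP^{i-1}\setminus\PP^{i-2}),\qquad1\leq i<n.
\]

Let $U=\Hom(K^{n-i},K^i)$ be the unipotent radical of the stabilizer of $\langle e_1,\ldots,e_i\rangle$. It is normal in $N$ and has a complement. By Hochschild--Serre for compact subgroups of the complement, it suffices to show that $\cH^*(U,Y_x,\mathcal F)=0$. The group $U$ acts trivially on $\PP^{i-1}$. We push forward along $\HT_\sigma$ and take stalks. We are reduced to proving $\cH^*(U,Y,\BB_{\psi_y})=0$ for the fibre $Y$ of $\partial_\Xi$ over a geometric point of $\PP^{i-1}\setminus\PP^{i-2}$. By \eqref{eq:base-change}, we may take this point of rank one.

The point is a line in the fibre of $\cO^i$ at $x_\sigma$. Let $\cE_i\supset\cO^i$ be the bundle on $\cX_{K,C}$ obtained by allowing a simple pole along this line. On $Y$, the map $(\sv_1,\ldots,\sv_i)$ extends to $\cE_i\to\cE_a$. Let $\cE'$ be the direct image on $\cX_C$ of $\cE_i\oplus(\cO^i)^{n-i-1}$. A section $(\lambda_{i+1},\ldots,\lambda_n)$ of $\cE'$ acts by
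\[
 \sv_l\longmapsto\sv_l+\sv(\lambda_l)\qquad(l>i).
\]
This preserves $\det\sv$ and $\HT_\sigma$. At $x_{\sigma'}$, for $\sigma'\ne\sigma$, it multiplies $\sv$ by a unitriangular matrix, so it preserves $\partial_\Xi$. By Theorem~\ref{thm:igusa}, we obtain an action of $\widetilde U$ on $Y$ which extends that of $U$.

On $U$, the map $\log[\psi_y]$ is $\ell(b_i\,\cdot\,)$ applied to the $i$th coordinate of $\lambda_{i+1}$. Neither $b_i(x_\sigma)$ nor the $i$th coordinate of the line is zero. So this map does not extend to $\cE'$, and Lemma~\ref{lem:vanishing} applies.
\end{proof}

\subsection{The open cell}

Write $N=U\rtimes N^-$, where $U=K^{n-1}$ is the last column and $N^-\subset\GL_{n-1}(K)$. Let $\cZ$ be the stack over $S$ of tuples $(a,\sv_1,\ldots,\sv_{n-1},\iota)$, where $a$ is a point of $\mathcal I$ and
\[
 0\longrightarrow\cO^{n-1}\xrightarrow{(\sv_1,\ldots,\sv_{n-1})}\cE_a
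 \xrightarrow{\ \iota\ }\cO_E(1)\longrightarrow0
\]
is exact on $\cX_K$. \emph{The stack $\cZ$ involves neither $x$ nor $y$.}

On $Y_x^\circ$, the image of $\sv_n$ in the line bundle $\cE_a/\cO^{n-1}$ has divisor $\Delta_x$. So there is a unique $\iota$ with $\iota(\sv_n)=t_x$. Conversely, $t_x$ lifts locally to $\cE_a$, since classes in $H^1(\cX_{K},\cO)$ vanish pro-\'etale locally. By Theorem~\ref{thm:igusa}, $Y_x^\circ\to\cZ$ is the $U$-torsor of lifts of $t_x$. Likewise $Y_y^\circ\to\cZ$ is the $U$-torsor of lifts of $t_y$. The sheaf $\BB_{\psi_y}$ on $Y_x^\circ$ descends to an $N^-$-equivariant sheaf $\mathcal L$ on $\cZ$, and $\BB_{\psi_x}$ on $Y_y^\circ$ descends to a sheaf $\mathcal L'$.

Write $H^i_c$ for the direct limit of the cohomology groups with support in closures of quasi-compact open subsets.

\begin{lemma}\label{lem:open}
There is a canonical isomorphism
\[
 \cH^i(N,Y_x,\jmath_!\BB_{\psi_y})\cong\varinjlim_{N'}H^i_c(\cZ/N',\mathcal L),
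\]
the limit being along traces over compact open subgroups $N'\subseteq N^-$. The same holds for $Y_y$, $\psi_x$ and $\mathcal L'$.
\end{lemma}

\begin{proof}
The period maps send $Y_x^\circ$ to $\prod_\sigma\mathbb A^{n-1}$, where $U$ acts by translations and $N^-$ acts linearly. Fix $N'$ and an $N'$-stable $\cO_K$-lattice $U_0\subset U$. Put $U_l=p^{-l}U_0$, and let $Y^l$ be the preimage of the polydisc spanned by $U_l$. These quasi-compact open subsets exhaust $Y_x^\circ$, and the closure $\overline Y{}^l$ in $Y_x$ lies in $Y^{l+1}$. The group $U_l$ preserves $Y^l$, and translates of $Y^l$ by other elements of $U$ are disjoint from it.

For $l'>l$, the space $Y^{l'}/U_{l'}N'$ is therefore open in both $Y_x/U_{l'}N'$ and $\cZ/N'$. It contains the image of $\overline Y{}^l$, which is closed in both. By excision, the two cohomology groups with support in this image agree, compatibly with traces. Now let $l'$ and then $l$ tend to infinity. On $\cZ/N'$ we obtain $H^i_c$. On $Y_x$, the direct limit of the local cohomology complexes of the $\overline Y{}^l$ is $\jmath_!\BB_{\psi_y}$, as one checks on stalks. Passing to the limit over $N'$ proves the lemma.
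\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exchange}]
A point of $Y_x^\circ\times_\cZ Y_y^\circ$ carries lifts $\sv_n$ of $t_x$ and $\sv_n'$ of $t_y$. Since $\iota$ kills $t_y\sv_n-t_x\sv_n'$, we can write
\[
 t_y\sv_n-t_x\sv_n'=\sum_{i<n}c_i\sv_i,\qquad c_i\in H^0(\cX_K,\cO_E(1)).
\]
Define a function $\Theta$, with values in $1+\cO^{\circ\circ}$, by
\[
 \log[\Theta]=\ell(b'c_{n-1}).
\]
An element $(u,u')\in U\times U$ adds $t_yu_{n-1}-t_xu'_{n-1}$ to $c_{n-1}$. Hence it multiplies $\Theta$ by $\psi_y(u)\psi_x(u')^{-1}$. Multiplication by $[\Theta]^{-1}$ thus descends to an isomorphism
\[
 \mathcal L\cong\mathcal L'.
\]
It is $N^-$-equivariant, because $N^-$ fixes $c_{n-1}$ and $\psi_x=\psi_y$ on $N^-$. By Proposition~\ref{prop:boundary} and Lemma~\ref{lem:open}, it induces
\begin{equation}\label{eq:exchange}
 \cH^q(N,Y_x,\BB_{\psi_y})\cong\cH^q(N,Y_y,\BB_{\psi_x}).
\end{equation}

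The construction is compatible with changes of $S$ and $k$. It is also compatible with the Hecke operators, which act through $\mathcal I$. The element $s$ multiplies $\sv_{n-1}$ by $p$ and fixes $\sv_n$ and $\sv_n'$. So it replaces $\Theta$ by $\Theta^{1/p}$, and \eqref{eq:exchange} commutes with $\Phi$.

Finally, let $g\in W_E$. Let it act on $Y_x^\circ\times_\cZ Y_y^\circ$ over its action on $\cS^\circ$, keeping $a,\sv_1,\ldots,\sv_n$ and replacing $\iota$ by $\xi(g)\iota$ and $\sv_n'$ by $\xi(g)^{-1}\sv_n'$. This fixes $\Theta$. On $Y_x$ it is the Galois action of Section~\ref{subsec:shimura}. On $Y_y$ it is $\mathsf d(g)$, together with the action on the base. Now localize \eqref{eq:exchange} at $\fm$, take $\Phi$-invariants, and apply \eqref{eq:whittaker-cohomology}.
\end{proof}

\section{The main theorem and its consequences}\label{sec:main}

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H3)}. There is a finitely generated faithful $\TT$-module $\cV$ such that, for every open ideal $I\subset\TT$,
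\begin{equation}\label{eq:main}
 \VV(\bpi[I])^{\oplus\dim\rho}\cong\rho\otimes_\TT(\cV/I\cV)^\vee
\end{equation}
as $\TT[W_E]$-modules. If $\fp$ is $\fm$ or the kernel of a $\Z_p$-algebra map $\TT\to\overline\Q_p$, then $\VV(\pi_\fp)$ has finite dimension $d\geq1$ over the residue field of $\fp$, and
\[
 \VV(\pi_\fp)^{\oplus\dim\rho}\cong\rho_\fp^{\oplus d}.
\]
\end{theorem}

\begin{proof}
Put $\cV=\cV(\bpi^\vee)$. It is finitely generated and faithful, by Corollary~\ref{cor:casimir} and Theorem~\ref{thm:faithful}.

In Theorem~\ref{thm:exchange}, take $I$-torsion and pass to the limit over $S$. Both functors are left exact. The left side becomes $\VV(\sH[I])$, which depends only on the $\TT[G]$-module $\sH[I]\cong\bpi[I]^{\oplus\dim\rho}$. This module belongs to $\cC$. By Theorem~\ref{thm:local} and Lemma~\ref{lem:connected}, the right side becomes
\[
 V(\sH[I])=\rho\otimes_\TT V(\bpi[I])=\rho\otimes_\TT(\cV/I\cV)^\vee,
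\]
with $W_E$ acting through $\rho$. This proves \eqref{eq:main}. Since $\cV/\fm\cV\ne0$, it also proves the assertion for $\fp=\fm$.

Let $\fp$ have characteristic zero, and put $\Pi^\circ=\varprojlim_k\bpi[\fp,p^k]$. The $p$-power torsion of the noetherian module $\bpi^\vee/\fp\bpi^\vee$ is bounded. So the systems $(\Pi^\circ/p^k)_k$ and $(\bpi[\fp,p^k])_k$ are isomorphic as pro-objects. The limit of \eqref{eq:main} for $I=(\fp,p^k)$ gives
\[
 \VV(\pi_\fp)^{\oplus\dim\rho}\cong\rho\otimes_\TT\Hom_{\Z_p}(\cV/\fp\cV,\Q_p).
\]
A finitely generated faithful module has a nonzero finite-dimensional fibre at every prime. The result follows by comparing dimensions.
\end{proof}

\begin{corollary}\label{cor:determination}
Under {\rm(H1)--(H3)}, the $G$-representation $\pi_\fp$ is nonzero and determines $\rho_\fp$ up to isomorphism. If some indecomposable summand of $\rho_\fp$ has multiplicity one, then $\VV(\pi_\fp)$ is a finite direct sum of copies of $\rho_\fp$.
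\end{corollary}

\begin{proof}
By the Krull--Schmidt theorem, the multiplicity of an indecomposable $W_E$-representation in $\rho_\fp$ is $(\dim\rho)/d$ times its multiplicity in $\VV(\pi_\fp)$. Here $\dim\rho=n^{[K:E]}$ and $d=\dim\VV(\pi_\fp)$. Since $W_E$ is dense in $\Gal_E$, this determines $\rho_\fp$. A summand of multiplicity one forces $\dim\rho$ to divide $d$.
\end{proof}

We finish with $n=2$ and $E=\Q_p$. Identify $N_0$ with $\cO_K$, and let $N_\ell\subset N_0$ be the kernel of $\ell$. For $\pi$ killed by $p$, the space $\pi^{N_\ell}$ is a module over $\F_p[[N_0/N_\ell]]=\F_p[[z]]$, with the Hecke operator $F=\sum_{u\in N_\ell/pN_\ell}us$. Let $P$ run over its admissible, finitely generated $\F_p[[z]][F]$-submodules which are stable under $\diag(\Z_p^\times,1)$. Each $P^\vee[1/z]$ is an \'etale $(\varphi,\Gamma)$-module, in which the usual left inverse of $\varphi$ is the transpose of $F$. Up to a twist, Breuil's functor \cite{Bre15}, in the covariant form of \cite[\S~2.1]{BHH25a}, is
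\[
 V_{\rm Br}(\pi)=\varinjlim_P\Hom_{L,\varphi}(P^\vee[1/z],C_0).
\]

\begin{corollary}\label{cor:tensor}
Assume {\rm(H1)--(H3)}, with $n=2$ and $E=\Q_p$, and suppose as usual that $\pi_\fm$ has a central character. Then $V_{\rm Br}(\pi_\fm)$ has finite dimension $d\geq1$ over $\TT/\fm$, and up to a twist by a character
\[
 V_{\rm Br}(\pi_\fm)^{\oplus2^{[K:\Q_p]}}\cong
 \bigl(\operatorname{ind}_K^{\otimes\Q_p}(r\bmod\fm)\bigr)^{\oplus d}.
\]
\end{corollary}

The assumption on the central character is automatic, since the centre acts on the cohomology at each finite level through spherical Hecke operators.

\begin{proof}
Put $\pi=\pi_\fm\in\cC$. We may take $t=\log[\varepsilon]$, so that $b'=1$ and $\psi_x$ is the pullback of $\psi$ from the first factor of $\cS$. Apply Theorem~\ref{thm:local} to this factor. With Lemma~\ref{lem:connected}, it gives $\VV(\pi)=V(\pi)$. On $\Phi$-invariants we have $\varphi^{-1}=s$. So, up to the central character, $g\in W_{\Q_p}$ acts by $\diag(\chi_{\rm cyc}(g),1)$ and the Galois action on $C_0$. This is also the action on $V_{\rm Br}(\pi)$. By Theorem~\ref{thm:main}, it remains to identify the two spaces.

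By Lemma~\ref{lem:lift} and its proof, $V(\pi)$ consists of the continuous $\F_p[[z]]$-linear maps $w:(\pi^{N_\ell})^\vee\to C_0$ with
\begin{equation}\label{eq:breuil}
 w(m')=\sum_{i=0}^{p-1}\varepsilon^{-i}\,w(m'\varepsilon^iF)^p.
\end{equation}
If $w$ factors through some $P^\vee$, this says that $w$ commutes with $\varphi$. So $V_{\rm Br}(\pi)\subseteq V(\pi)$.

Conversely, let $w\in V(\pi)$. By Lemma~\ref{lem:wh} and \eqref{eq:whq}, its image is a compact $\F_p[[z]]$-submodule of a finite-dimensional $L$-subspace of $C_0$. It is therefore finitely generated. By \eqref{eq:breuil}, the field $L'$ that it generates over $L$ satisfies $L'=LL'^p$, so $L'/L$ is finite and separable. The $\varepsilon^{-i}$ are then linearly independent over $L'^p$, and \eqref{eq:breuil} shows that $\ker w$ is stable under $F$. Thus $P_w=(\ker w)^\perp$ is an admissible $\F_p[[z]][F]$-submodule of $\pi^{N_\ell}$.

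Choose a finite subgroup of $P_w$ through whose dual $w$ factors modulo $\fm_{C_0}$, and let $P'$ be the submodule it generates. On $P'^\perp$, the map $w$ has positive valuation and satisfies \eqref{eq:breuil}, so it vanishes. Hence $P_w=P'$ is finitely generated. The finitely many $P_w$, for $w\in V(\pi)$, are permuted by $\diag(\Z_p^\times,1)$. Their sum is one of the modules $P$, so $V(\pi)\subseteq V_{\rm Br}(\pi)$.
\end{proof}

\end{document}
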